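\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[The optimal frequency condition]{The Optimal Frequency Condition for Quasi-periodic Schr\"odinger Operators on $\Z^d$ with Finitely Smooth Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cao, Shi and Zhang proved Green's function estimates for quasi-periodic Schr\"odinger operators on $\Z^d$ with small hopping, an even $C^2$-cosine like potential and a Diophantine frequency. We prove such estimates for every $C^m$ potential that takes each value at most $m$ times, under an arithmetic condition on the frequency which is necessary and sufficient. Under this condition wave packets spread at most logarithmically, and the integrated density of states (IDS) is $\frac1m$-H\"older continuous. Without it they spread like a power of time, at every coupling. For $C^2$-cosine like potentials, even or not, the condition is equivalent to strong dynamical localization at small hopping, and it gives arithmetic Anderson localization and absolute continuity of the IDS.
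\end{abstract}
\maketitle

\section{Introduction and main results}

The subject of this paper is the quasi-periodic Schr\"odinger operator
\begin{equation}\label{model}
H(\theta)=\e\Delta+v(\theta+x\cdot\omega)\delta_{x,y},\qquad x,y\in\Z^d,\quad\theta\in\T=\R/\Z.
\end{equation}
Here $\e>0$, $\Delta(x,y)=\delta_{|x-y|,1}$ and $|x|=\sum|x_i|$. We write $\|\xi\|=\dist(\xi,\Z)$ and always assume $\|x\cdot\omega\|\ne0$ for $x\ne0$. The spectrum $\Sigma$ and the IDS $\cN$ are then independent of $\theta$.

Let $m\ge2$. We say that $v\in C^m(\T;\R)$ has \emph{valence $m$} if every $\theta$ has a least $j\in\{1,\dots,m\}$ with $v^{(j)}(\theta)\neq0$, and these multiplicities add up to at most $m$ on each level set of $v$. Valence $2$ means exactly that $v$ is \emph{$C^2$-cosine like}: it has two critical points, both non-degenerate. By Rolle's theorem, every $C^\infty$ function without flat points has valence $m$ for some $m$. This includes all non-constant analytic functions.

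We measure the frequency by
\begin{equation}\label{B}
B(\omega)=\sup_S\frac1{\#S}\sum_{x\in S\setminus\{0\}}\log\frac1{\|x\cdot\omega\|},
\end{equation}
where $S$ runs over the finite connected subsets of $\Z^d$ containing $0$. Our aims are the following.
\begin{itemize}
\item To prove Green's function estimates for every valence when $B(\omega)<\infty$.
\item To derive localization and the endpoint regularity of the IDS from them.
\item To show that the condition $B(\omega)<\infty$ cannot be weakened.
\end{itemize}

For $d=1$ and Diophantine $\omega$, localization for $C^2$-cosine like potentials goes back to Sinai \cite{Sin} and Fr\"ohlich--Spencer--Wittwer \cite{FSW}; see also \cite{FV}, and \cite{Din} for $d\geq2$. Our starting point is the work of Cao, Shi and Zhang \cite{CSZ23}. For all $d$, even $v$ of valence $2$ and Diophantine $\omega$, they obtained Green's function estimates, arithmetic Anderson localization, strong dynamical localization and $(\frac12-)$-H\"older continuity of $\cN$. They removed the evenness in \cite{CSZ24}. In \cite{CSZ26} they proved Anderson localization and $(\frac1m-)$-H\"older continuity for analytic $v$, where $m$ bounds the number of roots of $v-E$ in a strip. For the cosine itself, Ge, You and Zhou \cite{GYZ} allow exponentially resonant phases. For $d=1$ and valence $2$, the exponent $\frac12$ and the absolute continuity of $\cN$ are in \cite{XGW,GWX}. All these results assume a Diophantine frequency.

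Less is known for other frequencies. Put
$$\beta_\omega(\xi)=\limsup_{|k|\to\infty}\frac1{|k|}\log\frac1{\|\xi-k\cdot\omega\|}.$$
For $d=1$, valence $2$ and $\beta_\omega(0)<\infty$, Liang, Wang and You \cite{LWY} proved H\"older continuity of the Lyapunov exponent. If $d=1$ and $\beta_\omega(0)=\infty$, Gordon's argument \cite{Gor} excludes eigenvalues. For the related problem of reducing cocycles with several frequencies, the Brjuno condition is sufficient \cite{CM}, and \cite{BCL} compares it with the weaker necessary condition of subexponential small divisors. The next statement locates \eqref{B} among these conditions.

\begin{prop}\label{arith}
Let $\alpha_j=\min_{0<|x|\le2^j}\|x\cdot\omega\|$.
\begin{itemize}
\item[(a)] The Brjuno condition $\sum_j2^{-j}\log\alpha_j^{-1}<\infty$ implies $B(\omega)<\infty$, and this implies $\beta_\omega(0)<\infty$.
\item[(b)] If $d=1$, then $B(\omega)<\infty$ if and only if $\beta_\omega(0)<\infty$.
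\item[(c)] Let $d\ge2$ and let $\omega_1$ be irrational. For a.e.\ $(\omega_2,\dots,\omega_d)$, $B(\omega)<\infty$ if and only if $\omega_1$ is a Brjuno number. In particular, there are $\omega$ with $\beta_\omega(0)=0$ and $B(\omega)=\infty$.
\end{itemize}
\end{prop}

\subsection{Main results}
Multiplying $H$ by a constant, we may assume $|v^{(j)}|\le\frac1{10}$ for $0\le j\le m$. Put
$$A=4m^2,\qquad K=A^{10m^2},\qquad \kappa=\frac1{3000K^5},\qquad \ell_n=K^n,\qquad\delta_n=\e^{K^{n-3}}.$$
In Theorems \ref{main}--\ref{ids} we assume that $v$ has valence $m$, that $B(\omega)<\infty$, and that
\begin{equation}\label{small}
0<\e\le c(v,m,d)\,e^{-2K^6B(\omega)}
\end{equation}
with $c(v,m,d)>0$ sufficiently small.

\subsubsection{Quantitative Green's function estimates}
For $\Lambda\subset\Z^d$ let $G_\Lambda(\theta;E)=(H_\Lambda(\theta)-E)^{-1}$, extended by zero, where $H_\Lambda$ is the restriction of $H$ to $\Lambda$.

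\begin{thm}\label{main}
For every $E\in[-\frac14,\frac14]\supset\Sigma$ and $n\ge1$ there are at most $m$ disjoint arcs $W\subset\T$ of length at most $\delta_{n-1}^{10}$, and sets $0\in P_W\subset\Z^d$ with $\#P_W\le m^n$ and $\diam P_W\le4m\ell_n$, such that the following holds for every $\theta$. Call $b+P_W$ an \emph{$n$-cluster with center $b$} if $\theta+b\cdot\omega\in W$, and let $R_n(\theta)$ be the union of the $n$-clusters.
\begin{itemize}
\item {\rm(\textbf{Green's function estimates})} Distinct $n$-clusters are at distance at least $\ell_n$. Let $\Lambda=\Z^d\setminus R_n(\theta)$. If $\|\theta'-\theta\|\le\delta_n^3$, $E'\in\mathbb C$ and $|E'-E|\le\delta_n^3$, then
\begin{align}
\|G_\Lambda(\theta';E')\|&\le\delta_n^{-2}\quad\text{on $\ell^1$ and on $\ell^2$},\label{norm}\\
|G_\Lambda(\theta';E')(x,y)|&\le\e^{\frac12|x-y|-6m^2\ell_{n-1}}.\label{decay}
\end{align}
\item {\rm(\textbf{Center Theorem})} A set of diameter at most $\ell_{n+2}$ contains at most $m$ centers. If $m=2$ and it contains centers $b\ne b'$, then
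\begin{equation}\label{center1}
\|\cN(E)-(\lambda\pm(b-b'))\cdot\omega\|\le\delta_{n-1}
\end{equation}
for some sign and some $\lambda\in\Z^d$ with $|\lambda|\le3\ell_n$. If $v$ is also even, then
\begin{equation}\label{center2}
\|2\theta+(b'+b''-\lambda')\cdot\omega\|\le\delta_{n-1}
\end{equation}
for some $b''\in\{b,b'\}$ and some $\lambda'\in\Z^d$ with $|\lambda'|\le17\ell_n$.
\end{itemize}
\end{thm}

\subsubsection{Arithmetic version of localization}

\begin{thm}\label{AL}
Let $m=2$. For every $\theta$, the part of $H(\theta)$ in
$$\{E:\ \beta_\omega(\cN(E))<\kappa|\log\e|\}$$
is pure point, with eigenfunctions that are $O(\e^{|x|/20})$. Consequently $H(\theta)$ has Anderson localization for a.e.\ $\theta$. If $v$ is even, it has Anderson localization whenever $\beta_\omega(2\theta)<\kappa|\log\e|$.
\end{thm}

\begin{thm}\label{DL}
{\rm(a)} For every $m$ and all $\theta,t,x,y$,
$$|e^{itH(\theta)}(x,y)|\le(1+|t|)^{K^3}\e^{\frac{|x-y|}{20m}-2K}.$$
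{\rm(b)} If $m=2$ and $|x|\ge1000K$, then
$$\int_\T\sup_{t}|e^{itH(\theta)}(x,0)|\,d\theta\le2\e^{\kappa|x|/8}.$$
{\rm(c)} Let $m=2$, let $v$ be even and let $\beta_\omega(2\theta)<\kappa|\log\e|$. Choose $k_0$ such that $\|2\theta-k\cdot\omega\|>\e^{\kappa|k|}$ for $|k|\ge k_0$. Then $\sup_t|e^{itH(\theta)}(x,0)|\le\e^{|x|/20}$ for $|x|\ge\max(3k_0,1000K)$.
\end{thm}

\begin{rem}
The phases covered in \cite{CSZ23} all satisfy $\beta_\omega(2\theta)=0$, and the dynamical bounds stated there concern polynomial moments.
\end{rem}

\subsubsection{Regularity of the IDS}

\begin{thm}\label{ids}
For all $E\in\R$ and $\rho>0$,
$$\cN(E+\rho)-\cN(E-\rho)\le C(v,m)\rho^{1/m}.$$
If $m=2$, then $\cN$ is moreover absolutely continuous.
\end{thm}

\begin{rem}
For $m=2$ this gives the exponent $\frac12$ that was left open in \cite{CSZ23}. By unique ergodicity the finite volume IDS converges uniformly in $\theta$ and $E$, so the bound also holds, with twice the constant, in all boxes that are large in terms of $\rho$.
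\end{rem}

\subsubsection{Necessity of the frequency condition}
For $q>0$ let
$$X_q(t)=\int_\T\sum_x(1+|x|)^q|e^{itH(\theta)}(x,0)|\,d\theta .$$
\emph{Strong dynamical localization} means that for all $q$ this integral is finite with $\sup_t$ placed under the integral sign.

\begin{thm}\label{nec}
Let $B(\omega)=\infty$. Then for every Lipschitz $v$, every $\e>0$ and every $q>0$,
$$\limsup_{t\to\infty}\frac{\log X_q(t)}{\log t}\ge\frac q{60d}-1.$$
\end{thm}

Theorem \ref{DL}(a) is deduced from the Green's function estimates alone, and it gives $X_q(t)=O(\log^{q+d}t)$. Hence we have the following.

\begin{cor}
For $v$ of any valence, the following are equivalent:
\begin{itemize}
\item[(i)] $B(\omega)<\infty$;
\item[(ii)] the Green's function estimates of Theorem \ref{main} hold for all small $\e$;
\item[(iii)] for some $\e>0$ and all $q$, $X_q(t)=t^{o(1)}$ as $t\to\infty$.
\end{itemize}
For $C^2$-cosine like $v$, they are also equivalent to strong dynamical localization for some $\e>0$, and to strong dynamical localization for all small $\e$.
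\end{cor}

\begin{rem}
Two questions are not settled here. For $m>2$ we do not prove pure point spectrum. For $d\ge2$ we do not prove that $B(\omega)=\infty$ rules out pure point spectrum for a.e.\ $\theta$; for $d=1$ it does, by \cite{Gor}.
\end{rem}

\subsection{The strategy of the proof and comparison with previous works}
\subsubsection{Determinants instead of eigenvalue curves}
The proofs in \cite{FSW,CSZ23} follow eigenvalue curves, and level crossing is the main difficulty in \cite{CSZ23}. We fix $E$ and follow the determinant of a Schur complement. For analytic $v$ this idea is due to Bourgain \cite{Bou}, and \cite{CSZ26} extends it to many roots by a pigeonhole choice of scales, which we also use. We replace the counting of complex zeros by a lower bound on one derivative. Such bounds pass to products, as in Eliasson's work \cite{Eli}, and they need exactly $m$ derivatives.

\subsubsection{Geometric scales}
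Exponentially small divisors force the lengths to grow geometrically, as they do in the scheme of Imbrie and Mavi \cite{IM} for random operators. The usual loss of decay rate at each step is then not summable. We estimate the loss from all scales at once, along one path, and this is where \eqref{B} appears. The supremum is of the type studied in \cite{CGGK} under the name of greedy lattice animals.

\subsubsection{Necessity}
At the top of the spectrum there is a positive solution $\psi$, and $\log\psi$ is Lipschitz. If transport is slow, every $z$ with small $\|z\cdot\omega\|$ carries its own peak of $\log\psi$, of height comparable to $\log\|z\cdot\omega\|^{-1}$. The heights of the peaks on a connected set $S$ add up to $O(\#S)$.

\subsection{Organization of the paper}
Section \ref{pre} contains three lemmas. Theorem \ref{main} is proved in \S\ref{green}, and Theorems \ref{AL}--\ref{nec} in \S\ref{secAL}--\S\ref{secnec}. Proposition \ref{arith} is proved in the Appendix.

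\section{Preliminaries}\label{pre}
We write $T(\theta)=H(\theta)-E$, and $e_x$ for the standard basis vectors. For a matrix, $\|\cdot\|_1$ is the $\ell^1$ operator norm (the largest column sum), $\|\cdot\|_2$ is the $\ell^2$ operator norm, and $\|M\|_{C^m}=\max_{j\le m}\sup_\theta\|M^{(j)}(\theta)\|_1$.

Up to \S\ref{secids}, constants $C$ depend only on $v,m,d$. We take $\e$ so small that $(Cm^n)^C\le\delta_{n-1}^{-1}$ for all $n\ge0$ and all the constants that occur. Note that $\delta_{n+1}=\delta_n^K$ and $\e^{\ell_n}=\delta_{n+3}$. Taking a shortest path from $0$ to $k$ in \eqref{B} gives $\|k\cdot\omega\|\ge e^{-2B(\omega)|k|}$. So by \eqref{small},
\begin{equation}\label{dio}
\|k\cdot\omega\|\ge\delta_{n-1}\qquad\text{for }0<|k|\le\ell_{n+2}.
\end{equation}
Let $M,\tilde M$ be $p\times p$ matrix functions with $C^m$ norms at most $1$. By multilinearity and Hadamard's inequality,
\begin{equation}\label{det}
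|(\det M)^{(j)}|\le p^j\ \ (j\le m),\qquad\|\det M-\det\tilde M\|_{C^m}\le p^{m+1}\|M-\tilde M\|_{C^m}.
\end{equation}
The same bounds hold for cofactors. In particular $\|M^{-1}\|_1\le p/|\det M|$.

\begin{lem}\label{divided}
Let $f\in C^\mu(W)$, $\mu\geq1$, satisfy $|f^{(\mu)}|\ge a>0$ on an interval $W$.
\begin{itemize}
\item[(a)] Suppose that points $z_i\in W$ are $\gamma$-separated, $\gamma\le1$, that $|f^{(j)}(z_i)|\le s$ for $j<\mu_i$, where $\mu_i\le\mu$, and that $\sum\mu_i>\mu$. Then $a\le\mu!\,(2/\gamma)^\mu s$.
\item[(b)] If $|W|\le1$, the set $\{|f|\le s\}$ has measure at most $C_\mu(s/a)^{1/\mu}$.
\end{itemize}
\end{lem}
\begin{proof}
Take $\mu+1$ nodes in increasing order, using $z_i$ at most $\mu_i$ times. Their divided difference equals $f^{(\mu)}(\xi)/\mu!$ for some $\xi$, and its recursive definition bounds it by $(2/\gamma)^\mu s$. This proves (a). Part (b) follows, because a set of measure greater than $\mu\gamma$ contains $\mu+1$ points that are $\gamma$-separated.
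\end{proof}

\begin{lem}\label{param}
Let $T=H(\theta)-E$ with $E\in\mathbb C$. Suppose that for each $x\in\Lambda$ there is a vector $q_x$ supported in $\Lambda$ with $\|q_x\|_1\le Q$ and $\|Tq_x-e_x\|_1\le\frac12$. Then $\|G_\Lambda\|_1,\|G_\Lambda\|_2\le2Q$.
\end{lem}
\begin{proof}
A Neumann series gives a right inverse of $T_\Lambda$ on $\ell^1$ of norm at most $2Q$. Since $T_\Lambda$ equals its transpose, it is injective on $\ell^\infty\supset\ell^1$. So it is invertible on $\ell^1$ with a symmetric inverse, and Schur's test gives the $\ell^2$ bound.
\end{proof}

The bounded measurable operator families with $Y(\theta+z\cdot\omega)(x,y)=Y(\theta)(x+z,y+z)$ form a von Neumann algebra with the normalized trace $\tau(Y)=\int Y(\theta)(0,0)d\theta$. For self-adjoint $Y$ put $\nu(Y)=\tau(1_{(-\infty,0)}(Y))$. Since $\cN$ is continuous \cite{CS}, we have $\cN(E)=\nu(T)$. We use two standard facts. First, $\nu$ is constant on norm-continuous paths of invertible self-adjoint elements. Second, $\tau(p)+\tau(p')\le1$ for projections whose ranges intersect trivially.

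\begin{lem}\label{trace}
Let $R(\theta)\subset\Z^d$ be sets such that $1_R$ lies in this algebra, and let $T^R=T_{R^c}\oplus1_R$. Then
\begin{equation}\label{inter}
0\le\cN(E)-\nu(T^R)\le\tau(1_R).
\end{equation}
If $\|G_{R(\theta)^c}(\theta;E)\|_2\le1/(2\rho)$ for all $\theta$, then $\cN(E+\rho)-\cN(E-\rho)\le\tau(1_R)$.
\end{lem}
\begin{proof}
The negative subspace of $T_{R^c}$ meets the non-negative subspace of $T$ trivially, and the same is true with the signs exchanged. This gives \eqref{inter}. Under the last hypothesis $\nu(T^R)$ is constant for energies in $[E-\rho,E+\rho]$, and we apply \eqref{inter} at both ends.
\end{proof}

\section{Quantitative Green's function estimates}\label{green}
Fix $E\in[-\frac14,\frac14]$.

\subsection{Induction hypothesis}
Step $n\ge0$ consists of a family $\cW_n$, possibly empty, of disjoint closed arcs, called \emph{windows}. A window $W$ carries an integer $\mu_W\geq1$ (its \emph{order}), a finite set $P_W\ni0$, and two real $C^m$ matrix functions on $W$. These are a $\Z^d\times P_W$ matrix $\Phi_W$ and a symmetric $P_W\times P_W$ matrix $M_W$. We extend $P_W\times P_W$ matrices by zero rows, and put $D_W=\det M_W$. Clusters and $R_n(\theta)$ are defined as in Theorem \ref{main}. The hypotheses are as follows.
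\begin{itemize}
\item[\textbf{(H1)}] $\sum_W\mu_W\le m$, $\#P_W\le m^n$ and $\diam P_W\le4m\ell_n$. Clusters with distinct centers are at distance at least $\ell_n$. If $n\ge1$, then $|W|\le\delta_{n-1}^{10}$.
\item[\textbf{(H2)}] The rows of $\Phi_W$ in $P_W$ form the identity, and the rows at distance at least $\ell_{n-1}$ from $P_W$ vanish. Moreover,
$$\|T\Phi_W-M_W\|_{C^m}\le\delta_{n+1}^4,\quad\|\Phi_W\|_1\le2-2^{-n},\quad\|M_W\|_{C^m}\le1-2^{-n-1}.$$
\item[\textbf{(H3)}] $|D_W^{(\mu_W)}|\ge\delta_n$ on $W$, and $|D_W|\ge\delta_n$ at the endpoints of $W$. If $n\ge1$ and $\mu_W=1$, then $D_W$ changes sign on $W$.
\item[\textbf{(H4)}] If $n\ge1$, each $n$-cluster is a union of $(n-1)$-clusters. Every $(n-1)$-cluster $b+P_W$ not contained in $R_n(\theta)$ satisfies $|D_W(\theta+b\cdot\omega)|\ge\delta_n$.
\item[\textbf{(H5)}] Each $W$ has $\mu_W$ \emph{marks} $u\in P_W$, counted with repetition. If $n\ge1$, there is an injection $(W',u')\mapsto(W,u)$ from the marks of step $n$ to those of step $n-1$ such that $W'+u'\cdot\omega\subset W+u\cdot\omega$.
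\end{itemize}

\subsection{The initial step}
Given $E_0$, surround the roots of $v-E_0$ by small disjoint arcs, with the multiplicities as orders. The same arcs serve for $E$ near $E_0$. By compactness there is $c_0=c_0(v)>0$ such that for every $E$ we get a family $\cW_0$ with $\sum\mu_W\le m$, with $|v^{(\mu_W)}|\ge c_0$ on $W$, and with $|v-E|\ge c_0$ outside the interiors of the windows. Take $P_W=\{0\}$, $\Phi_W=e_0$, $M_W=v-E$ and all marks equal to $0$. The hypotheses hold, since $\|T\Phi_W-M_W\|_{C^m}=2d\e$.

\subsection{The Green's function at step $n$}\label{Gn}
Assume the hypotheses up to a step $n\ge1$. We prove \eqref{norm} and \eqref{decay}. Write $T'=H(\theta')-E'$ and $R_j=R_j(\theta)$.

\emph{The norm.} Call $x$ \emph{simple} if $x\notin R_1$. Then $|v(\theta'+x\cdot\omega)-E'|\ge\delta_1/2$, by the initial step and (H4). We put $q_x=e_x/(v(\theta'+x\cdot\omega)-E')$. The vector $T'q_x-e_x$ is supported on the neighbors of $x$ and has norm at most $\e^{3/4}$.

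Any other $x\in\Lambda$ lies in $R_j\setminus R_{j+1}$ for some $1\le j<n$. By (H4), its $j$-cluster $\Gamma=b+P_W$ is disjoint from $R_{j+1}$. We call $\Gamma$ a \emph{cell of level $j$}. Distinct cells are disjoint. The set $\Gamma^+=\{z:\dist(z,\Gamma)\le\ell_{j-1}\}$ meets no other $j$-cluster, so it lies in $\Lambda$. Let $q_x$ be the translate by $b$ of
\begin{equation}\label{qx}
\Phi_WM_W^{-1}e_{x-b},\quad\text{evaluated at }\theta+b\cdot\omega .
\end{equation}
By (H4), $\|M_W^{-1}\|_1\le m^j/\delta_{j+1}$ at this point. So $\|q_x\|_1\le\frac14\delta_{j+1}^{-2}$, and (H2) gives
$$\|T'q_x-e_x\|_1\le\delta_{j+1}^2+2\delta_n^3\|q_x\|_1\le\tfrac12.$$
Both $q_x$ and $T'q_x$ are supported in $\Gamma^+$. In all cases $\|q_x\|_1\le\frac14\delta_n^{-2}$, and Lemma \ref{param} gives \eqref{norm}.

\emph{The decay.} Let $\psi=G_\Lambda(\theta';E')e_y$. By symmetry of $T'$,
$$\psi(x)=q_x(y)-\sum_z(T'q_x-e_x)(z)\psi(z).$$
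Therefore
\begin{align*}
|\psi(x)|&\le\e^{3/4}\max_{|z-x|=1}|\psi(z)|&&\text{for simple }x\ne y,\\
\max_\Gamma|\psi|&\le\tfrac12\max_{\Gamma^+}|\psi|&&\text{for cells with }y\notin\Gamma^+.
\end{align*}
Start at $x$ with $\psi(x)\ne0$, and move repeatedly to a point where the maximum on the right is attained. Stop on reaching $y$ or a cell with $y\in\Gamma^+$. Each move at least doubles $|\psi|$. So the walk stays in $\Lambda$ and stops, and by the second inequality it visits no cell twice. Let $s$ be the number of moves from simple sites. Let $V$ be the sum of $\ell_j$ over the visited cells, where $j$ is the level. Then
\begin{equation}\label{walk}
|\psi(x)|\le\e^{3s/4}\delta_n^{-2},\qquad|x-y|\le s+5mV.
\end{equation}
We claim that
\begin{equation}\label{sparse}
V\le2m\ell_{n-1}+s/K.
\end{equation}
Assume $V>0$. For each visited cell $\Gamma=b+P_W$ choose a mark $u$ of $W$ and put $x_\Gamma=b+u\in\Gamma$. Then $\theta+x_\Gamma\cdot\omega\in W+u\cdot\omega$. Join consecutive points of the walk by shortest paths, and join each $x_\Gamma$ to the point of the walk in $\Gamma$. This gives a connected set $S$ with $\#S\le s+10mV$.

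By (H5), the arcs $W+u\cdot\omega$ of all steps form at most $m$ nested chains. The cells assigned to one of these chains contribute at least $V/m$ to $V$. Let $\Gamma_*$ have the largest level among them. If $\Gamma$ is another one, of level $j$, then the phases of $x_\Gamma$ and $x_{\Gamma_*}$ lie in the same arc of step $j$. Hence
$$0<\|(x_\Gamma-x_{\Gamma_*})\cdot\omega\|\le\delta_{j-1}=\e^{\ell_j/K^4}.$$
The points $x_\Gamma$ are distinct, so \eqref{B} applied to $S-x_{\Gamma_*}$ gives
$$K^{-4}|\log\e|\,(V/m-\ell_{n-1})\le B(\omega)(s+10mV).$$
Since $B(\omega)\le|\log\e|/(2K^6)$, this proves \eqref{sparse}.

By \eqref{walk} and \eqref{sparse}, $\frac34s\ge\frac12|x-y|-5m^2\ell_{n-1}$. As $\delta_n^{-2}\le\e^{-\ell_{n-1}}$, we obtain \eqref{decay}.

\begin{rem}
The proof works for every $\Lambda\subset\Z^d\setminus R_n$ that contains $\Gamma^+$ whenever it meets a cell $\Gamma$. These sets correspond to the $n$-good sets of \cite{CSZ23}.
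\end{rem}

\subsection{The windows of step $n+1$}\label{windows}
Assume the hypotheses up to a step $n\ge0$, and put $p=m^n$.

\emph{Choice of a scale.} Call $z\in W\in\cW_n$ \emph{special} if $D_W(z)D_W'(z)=0$, and write $W=W(z)$ and $D_z=D_W$. By (H3) and Rolle's theorem there are at most $2m$ special points. For special $z,z'$ consider the numbers
\begin{equation}\label{numbers}
|D_z^{(j)}(z)|\quad(0\le j\le m),\qquad\|z'-z-k\cdot\omega\|\quad(|k|\le2\ell_{n+1}).
\end{equation}
By \eqref{dio}, each pair $z,z'$ gives at most one number of the second kind in $[0,\delta_n]$. So at most $7m^2$ of the numbers \eqref{numbers} lie in $[0,\delta_n]$. Hence we can choose $\gamma=\delta_n^{A^i}$ with $1\le i\le7m^2+1$ such that
\begin{equation}\label{gap}
\text{none of the numbers \eqref{numbers} lies in }(\gamma^A,\gamma].
\end{equation}
Put $r=\gamma^{m+2}$. The choice of $A$ and $K$ gives
$$4\gamma^A\le r^{m+1},\qquad r^{m(m+1)}\ge2\delta_{n+1},\qquad 2r\le\delta_n^{10}.$$

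\emph{Orders.} Let $\mu(z)$ be the least $j\ge0$ with $|D_z^{(j)}(z)|>\gamma$. By (H3), $\mu(z)\le\mu_{W(z)}$. If $\mu(z)\ge1$, then $z$ is at distance more than $\gamma$ from the endpoints of $W(z)$, by (H3) and \eqref{det}. Among the special points with $\mu(z)\ge1$ choose a maximal set $Z$ with mutual distances greater than $\gamma$. By \eqref{gap}, each of the remaining ones is within $\gamma^A$ of $Z$. Lemma \ref{divided}(a) with $s=\gamma^A$ and $a=\delta_n$ shows that
\begin{equation}\label{orders}
\sum_{z\in Z\cap W}\mu(z)\le\mu_W .
\end{equation}
For $z\in Z$ and $|\theta-z|\le2r$ we have
\begin{equation}\label{jets}
|D_z^{(j)}(\theta)|\le3rp^m\quad(j<\mu(z)),\qquad|D_z^{(\mu(z))}(\theta)|\ge\gamma/2.
\end{equation}
This follows from \eqref{det} and \eqref{gap}, except for the second bound when $\mu(z)=m$, which is contained in (H3). Taylor's formula then gives
\begin{equation}\label{ring}
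|D_z(\theta)|\ge\frac{\gamma(r/2)^m}{2\,m!}-2\gamma^A\ge r^{m+1}\qquad\text{for }r/2\le|\theta-z|\le2r.
\end{equation}
A component of $\{|D_W|<r^{m+1}\}$ contains a minimum point of $|D_W|$, which is special and has $\mu\ge1$. So by \eqref{ring},
\begin{equation}\label{outside}
|D_W(\theta)|\ge r^{m+1}\qquad\text{for }\theta\in W\text{ with }\dist(\theta,Z)\ge r/2.
\end{equation}

\emph{Merging.} Join $z,z'\in Z$ if $\|z'-z-k\cdot\omega\|\le\gamma^A$ for some $|k|\le2\ell_{n+1}$. In each component $\cC$ of this graph choose a point $z_\cC$. For $z\in\cC$ there is $k_z\in\Z^d$ with
$$|k_z|\le2(m-1)\ell_{n+1},\qquad\|z-z_\cC-k_z\cdot\omega\|\le m\gamma^A,\qquad k_{z_\cC}=0.$$
To $\cC$ we attach the new window
$$W'=[z_\cC-r,z_\cC+r],\qquad\mu_{W'}=\sum_{z\in\cC}\mu(z),\qquad P_{W'}=\bigcup_{z\in\cC}(k_z+P_{W(z)}).$$
The arcs $J_z=W'+k_z\cdot\omega$ satisfy
$$[z-\tfrac r2,z+\tfrac r2]\subset J_z\subset[z-2r,z+2r]\subset W(z),$$
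and they are pairwise disjoint. Let $J=\bigcup_{z\in Z}J_z$. An $n$-cluster with center $b$ lies in exactly one $(n+1)$-cluster if $\theta+b\cdot\omega\in J$, and is disjoint from $R_{n+1}(\theta)$ otherwise. So (H4) follows from \eqref{outside}.

By \eqref{orders} we can give each $z\in Z$ its own $\mu(z)$ marks $u$ of $W(z)$. Taking the points $k_z+u$ as the marks of $W'$ yields (H5).

In (H1) only the separation needs proof. Let $b,b'$ be centers of step $n$ with phases in $J_z$ and $J_{z'}$, and let $|b-b'|\le2\ell_{n+1}$. Then $\|z'-z-(b'-b)\cdot\omega\|\le4r<\gamma$. By \eqref{gap}, $z$ and $z'$ lie in one component. Hence $b-k_z$ and $b'-k_{z'}$ have phases in the same $W'$, and by \eqref{dio} they coincide. So the two $n$-clusters belong to the same $(n+1)$-cluster. Distinct $(n+1)$-clusters are therefore at distance at least $2\ell_{n+1}-8m\ell_n\ge\ell_{n+1}$.

\subsection{The matrices of step $n+1$}\label{matrices}
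For $\theta\in W'$ put
$$\tilde M(\theta)=\bigoplus_{z\in\cC}M_{W(z)}(\theta+k_z\cdot\omega).$$
Let $\tilde\Phi(\theta)$ consist of the columns of the matrices $\Phi_{W(z)}(\theta+k_z\cdot\omega)$, translated by $k_z$. The pair $\tilde\Phi,\tilde M$ obeys the three bounds in (H2) of step $n$. If $n=0$, we take $\Phi_{W'}=\tilde\Phi$ and $M_{W'}=\tilde M$, and (H2) holds because $2d\e\le\delta_2^4$.

Let $n\ge1$. Fix the set $R=R_n(z_\cC)$, which contains $P_{W'}$, and put $G(\theta)=G_{R^c}(\theta;E)$. Since $r\le\delta_n^3$, the estimates \eqref{norm} and \eqref{decay} hold on $W'$. Let $\iota$ be the identity matrix of $P_{W'}$, extended by zero rows, and let $\chi$ be the indicator function of $\{x:\dist(x,P_{W'})<\ell_n\}$. Define
$$\Psi=\iota-GT\iota,\qquad M_{W'}=\iota^*T\Psi,\qquad\Phi_{W'}=\chi\Psi .$$
The matrix $M_{W'}$ is symmetric. Since $\tilde\Phi-\iota$ vanishes on $R$ and $G\iota=0$, we have
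$$\Psi=\tilde\Phi-G(T\tilde\Phi-\tilde M).$$
A derivative of $G$ of order at most $m$ is a sum of products of derivatives of $T$ and at most $m+1$ factors $G$. Thus $\|G\|_{C^m}\le C\delta_n^{-2m-2}$, and with \eqref{det} we get
\begin{equation}\label{close}
\|\Psi-\tilde\Phi\|_{C^m},\ \|M_{W'}-\tilde M\|_{C^m}\le\delta_{n+1}^3,\qquad\|D_{W'}-\det\tilde M\|_{C^m}\le\delta_{n+1}^2.
\end{equation}
The cofactors also change by at most $\delta_{n+1}^2$.

Next, $T\Psi$ vanishes outside $R$, and $R\setminus P_{W'}$ is at distance at least $\ell_n$ from $P_{W'}$. Hence
$$T\Phi_{W'}-M_{W'}=(1-\chi)T\Psi-T(1-\chi)\Psi .$$
Let $w(x)=\e^{-\dist(x,P_{W'})/4}$. Then $\|wTw^{-1}\|_{C^m}\le1$, and $\|wGw^{-1}\|_1\le2\e^{-6m^2\ell_{n-1}}$ by \eqref{decay}. So $w\Psi$ and $wT\Psi$ have $C^m$ norms at most $C\e^{-6m^2(m+1)\ell_{n-1}}\le C\e^{-\ell_n/8}$. Since $1-\chi\le\e^{\ell_n/4}w$,
$$\|T\Phi_{W'}-M_{W'}\|_{C^m}\le C\e^{\ell_n/8}\le\delta_{n+2}^4.$$
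Together with \eqref{close}, this proves (H2).

It remains to check (H3), for any $n\geq0$. Differentiate
$$\det\tilde M(\theta)=\prod_{z\in\cC}D_z(\theta+k_z\cdot\omega)$$
$\mu_{W'}$ times. By \eqref{jets}, the term in which each $D_z$ receives $\mu(z)$ derivatives has modulus at least $(\gamma/2)^m$. In every other term some $D_z$ receives fewer, so these terms add up to at most $Cp^{2m}r$. With \eqref{close} we obtain
\begin{equation}\label{lower}
|D_{W'}^{(\mu_{W'})}|\ge\gamma^{m+1}\ge\delta_{n+1}\quad\text{on }W'.
\end{equation}
At the endpoints, $|\det\tilde M|\ge r^{m(m+1)}\ge2\delta_{n+1}$ by \eqref{ring}, so $|D_{W'}|\ge\delta_{n+1}$. If $\mu_{W'}=1$, then $D_{W'}$ is monotone. By \eqref{ring} and \eqref{close} its modulus is smaller at $z_\cC$ than at both endpoints, so it changes sign. The induction is complete.

\subsection{The Center Theorem}
By \eqref{dio}, two centers at distance at most $\ell_{n+2}$ belong to different windows. This proves the first assertion. From now on $m=2$.

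Let $i_W(\theta)$ be the number of negative eigenvalues of $M_W(\theta)$. At a simple zero of $D_W$ some cofactor is non-zero. So the kernel is one-dimensional, and $i_W$ jumps by $\pm1$. For an arc $I=[\alpha,\alpha']$ write $[f]_I=f(\alpha')-f(\alpha)$. Put $\nu_n=\nu(T^{R_n})$.

\begin{lem}\label{label}
There are $\lambda_n\in\Z^d$ with $|\lambda_n|\le3\ell_n$ such that
$$\sum_{W\in\cW_n}[i_W]_W=0,\qquad\nu_n+\sum_{W\in\cW_n}[\theta\,i_W]_W=\lambda_n\cdot\omega\quad\text{in }\T.$$
\end{lem}
\begin{proof}
Decreasing the hopping to zero shows that $\nu_0$ is the measure of the set of $\theta$ outside the windows with $v(\theta)<E$. The sign of $v-E$ is constant on each complementary arc. This gives the case $n=0$, with $\lambda_0=0$.

For the inductive step define an operator $Y$ as follows. On each $n$-cluster in $R_n\setminus R_{n+1}$ it is the corresponding translate of $\Phi_W$ minus the identity, and its other columns vanish. Its range lies in $\ell^2(R_n^c)$. So $Y^2=0$, and $1+sY$ is invertible for all $s$. By (H2), the operator $(1+Y)^*T^{R_{n+1}}(1+Y)$ differs from
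$$T_{R_n^c}\oplus\bigoplus_{b+P_W\subset R_n\setminus R_{n+1}}M_W(\theta+b\cdot\omega)\oplus1_{R_{n+1}}$$
by at most $\delta_{n+1}^3$ in $\ell^2$ norm. Indeed, for $n\ge1$ the errors from different clusters have disjoint supports, and for $n=0$ the difference is a part of $\e\Delta$. The inverse of the displayed operator has norm at most $\delta_{n+1}^{-2}$. Hence
$$\nu_{n+1}=\nu_n+\sum_W\int_{W\setminus J}i_W\,d\theta.$$
By \eqref{outside}, $i_W$ is locally constant on the closure of $W\setminus J$. So the identities of step $n$ become
$$\sum_{z\in Z}[i_{W(z)}]_{J_z}=0,\qquad\nu_{n+1}+\sum_{z\in Z}[\theta\,i_{W(z)}]_{J_z}=\lambda_n\cdot\omega .$$
At the endpoints of $W'$ all eigenvalues of $\tilde M$ have modulus at least $|\det\tilde M|\geq2\delta_{n+1}$. By \eqref{close}, $i_{W'}(\theta)=\sum_{z\in\cC}i_{W(z)}(\theta+k_z\cdot\omega)$ there. This gives the identities of step $n+1$ with
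$$\lambda_{n+1}=\lambda_n-\sum_z[i_{W(z)}]_{J_z}\,k_z.$$
As $m=2$, at most one $k_z$ is non-zero. For it, $|k_z|\le2\ell_{n+1}$ and $\mu(z)=1$, so its coefficient has modulus at most $1$. Thus $|\lambda_{n+1}|\le3\ell_{n+1}$.
\end{proof}

Let $n\ge1$ and choose any points $\zeta_W\in W$. Lemma \ref{label} and \eqref{inter} give
\begin{equation}\label{gaplabel}
\Big\|\cN(E)+\sum_W[i_W]_W\,\zeta_W-\lambda_n\cdot\omega\Big\|\le2\sum_W\#P_W|W|\le\delta_{n-1}.
\end{equation}
Suppose that $b\ne b'$ are centers with $|b-b'|\le\ell_{n+2}$. Then there are two windows, both of order one. By (H3) and Lemma \ref{label} their jumps are $1$ and $-1$. Taking $\theta+b\cdot\omega$ and $\theta+b'\cdot\omega$ as the points $\zeta_W$ proves \eqref{center1}.

Now let $v$ be even. Let $\zeta$ be the zero of $D_W$ in the window containing $\theta+b'\cdot\omega$. Applying $\Phi_W(\zeta)$ to a vector in the kernel of $M_W(\zeta)$, we get $\varphi\ne0$ supported in $\{|x|\le9\ell_n\}$ with $\|T(\zeta)\varphi\|_1\le\delta_{n+1}^4\|\varphi\|_1$. The reflected vector $\varphi(-\,\cdot\,)$ satisfies the same bound for $T(-\zeta)$. By \eqref{norm} its support meets $R_n(-\zeta)$. So $-\zeta+\lambda'\cdot\omega$ lies in a window for some $|\lambda'|\le17\ell_n$. That window contains $\theta+b''\cdot\omega$ for some $b''\in\{b,b'\}$, and \eqref{center2} follows. Theorem \ref{main} is proved.

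\section{Arithmetic version of Anderson localization}\label{secAL}
Let $m=2$. Call $\xi\in\T$ \emph{resonant at length $L$} if $\|\xi-k\cdot\omega\|\le\e^{\kappa|k|}$ for some $k$ with $L/3\le|k|\le3L$. If $\beta_\omega(\xi)<\kappa|\log\e|$, this fails for all large $L$.

\begin{lem}\label{alt}
Let $E\in\Sigma$, let $\psi$ be a polynomially bounded solution of $H(\theta)\psi=E\psi$, and let $|x|\ge1000K$. Assume that $\cN(E)$ is not resonant at length $|x|$, or that $v$ is even and $2\theta$ is not. Then for $y=0$ or for $y=x$,
\begin{equation}\label{alteq}
|\psi(y)|\le\e^{|x|/17}\sum_z\e^{|z|/4}|\psi(y+z)|.
\end{equation}
\end{lem}
\begin{proof}
Choose $n\ge1$ with $1000\ell_n\le|x|<1000\ell_{n+1}$. Then $\delta_{n-1}\le\e^{3\kappa|x|}$. Suppose that both $0$ and $x$ are within $|x|/4$ of $R=R_n(\theta)$. Then there are centers with $|b|,|b'-x|\le0.26|x|$. They are distinct, and $|b-b'|\le\ell_{n+2}$. The lattice vectors in \eqref{center1} and \eqref{center2} have lengths between $|x|/3$ and $3|x|$, which contradicts the assumption.

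So $\dist(y,R)>|x|/4$ for $y=0$ or $y=x$. Since $G_{R^c}$ decays exponentially, we have $\psi(y)=-(G_{R^c}\,\e\Delta1_R\psi)(y)$. By \eqref{decay},
$$|\psi(y)|\le\e^{-24\ell_{n-1}}\sum_{|z|>|x|/4}\e^{|z|/2}|\psi(y+z)|,$$
and this implies \eqref{alteq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AL}]
By Schnol's theorem, the spectral measures are carried by the energies with a polynomially bounded solution $\psi\ne0$. After a translation, which does not change $\beta_\omega(2\theta)$, we may assume $\psi(0)\ne0$. Under either arithmetic hypothesis, Lemma \ref{alt} applies to all large $x$. For large $x$, \eqref{alteq} fails with $y=0$. So it holds with $y=x$, and $\psi(x)=O(\e^{|x|/20})$.

The continuous function $\cN$ maps $d\cN$ to Lebesgue measure on $[0,1]$, and $\beta_\omega(\xi)=0$ for a.e.\ $\xi$ by the Borel--Cantelli lemma. So the excluded energies form a $d\cN$-null set. Since $d\cN$ is the $\theta$-average of the spectral measure of any $e_x$, this set has zero spectral projection for a.e.\ $\theta$.
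\end{proof}

\section{Dynamical localization}
\begin{proof}[Proof of Theorem \ref{DL}(a)]
Let $z=E+i\eta$ with $|E|\le\frac14$ and $0<|\eta|\le\delta_1^3$. Choose $n\geq1$ with $\delta_{n+1}^3<|\eta|\le\delta_n^3$, and put $R=R_n(\theta)$ and $G=G_{R^c}(\theta;z)$. The Schur complement $F=(H-z)_R-\e^21_R\Delta G\Delta1_R$ satisfies $\|F^{-1}\|_2\le|\eta|^{-1}$ and
\begin{equation}\label{schur}
(H-z)^{-1}=G+(1_R-\e G\Delta1_R)F^{-1}(1_R-\e1_R\Delta G).
\end{equation}
Let $\varrho(x)$ be the lattice distance from $y$ to $x$ when jumps inside an $n$-cluster are free. It is $1$-Lipschitz and constant on clusters. A passage between two clusters costs at least $\ell_n$, so $|x-y|\le5m\varrho(x)+4m\ell_n$.

Put $w=\e^{-\min(\varrho,N)/4}$ with $N$ arbitrary. The matrix $wFw^{-1}-F$ has non-zero entries only between different clusters. By \eqref{decay} and Schur's test, its norm is at most
$$\sum_{|k|\ge\ell_n}\e^{|k|/4-6m^2\ell_{n-1}}\le\e^{\ell_n/8}\le|\eta|/2 .$$
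Hence $\|wF^{-1}w^{-1}\|_2\le2/|\eta|$. Also $\|wGw^{-1}\|_2\le2\e^{-6m^2\ell_{n-1}}$, so \eqref{schur} gives $\|w(H-z)^{-1}w^{-1}\|_2\le\e^{-\ell_n/2}$. Letting $N\to\infty$,
$$|(H-z)^{-1}(x,y)|\le\e^{\frac{|x-y|}{20m}-\ell_n}\le|\eta|^{-K^3/3}\e^{\frac{|x-y|}{20m}}.$$
Now integrate $e^{itz}(z-H)^{-1}$ over the rectangle with vertices $\pm\frac14\pm i\delta_1^3/(1+|t|)$. On its vertical sides the Neumann series bounds the entry by $C\e^{|x-y|/2}$. Since $\delta_1^{-K^3}=\e^{-K}$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DL}(b), (c)]
By Theorem \ref{AL}, for the phases concerned there is an orthonormal eigenbasis $(\psi_\alpha)$. Then $\sup_t|e^{itH}(x,0)|\le\sum_\alpha|\psi_\alpha(0)\psi_\alpha(x)|$. By the Cauchy--Schwarz inequality, the terms to which Lemma \ref{alt} applies contribute at most
$$\e^{|x|/17}\sum_z\e^{|z|/4}\sum_\alpha\big(|\psi_\alpha(z)\psi_\alpha(x)|+|\psi_\alpha(0)\psi_\alpha(x+z)|\big)\le\e^{|x|/20}.$$
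This proves (c). For (b), let $\mathcal E$ be the set of $E$ such that $\cN(E)$ is resonant at length $|x|$. The remaining terms contribute at most $1_{\mathcal E}(H(\theta))(0,0)^{1/2}$. The integral of this over $\theta$ is at most
$$d\cN(\mathcal E)^{1/2}\le\Big(\sum_{|k|\ge|x|/3}2\e^{\kappa|k|}\Big)^{1/2}\le\e^{\kappa|x|/8}.\qedhere$$
\end{proof}

\section{Regularity of the IDS}\label{secids}
For $W\in\cW_n$ let $a_W=\min_W|D_W^{(\mu_W)}|$. Let $b_W$ be $\delta_n$ plus the largest modulus on $W$ of a cofactor of $M_W$. Put
$$\sigma_W=(\#P_W)^{m+1}\,b_W\,|W|^{m-\mu_W}/a_W .$$

\begin{lem}\label{sigma}
We have $\sigma_W\le4/c_0$ for all windows of all steps.
\end{lem}
\begin{proof}
At step $0$, $\sigma_W\le2/c_0$. Let $W'$ be a window of step $n+1$, in the notation of \S\ref{windows}. If $\mu_{W'}<m$, then $b_{W'}|W'|^{m-\mu_{W'}}\le4r$. If $\#\cC\ge2$, then every non-zero cofactor of $\tilde M$ contains a factor $D_z$, so $b_{W'}\le4rp^m$ by \eqref{jets}. In both cases \eqref{lower} and $r=\gamma^{m+2}$ give $\sigma_{W'}\le(Cp)^C\gamma\le1$.

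Otherwise $W'$ lies in a window $W$ of order $m$, and $P_{W'}=P_W$. Then \eqref{close} gives $b_{W'}\le b_W$ and $a_{W'}\ge(1-\delta_{n+1})a_W$. The lemma follows, since $\prod_n(1-\delta_{n+1})\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ids}]
It suffices to treat $E\in\Sigma$ and $8\rho\le c_0$. Let $n\ge0$ be least with $\delta_{n+1}^2\le8\rho$. Let $R(\theta)$ be the union of those $n$-clusters at which $M_W$ is singular or $\|M_W^{-1}\|_1>1/(8\rho)$.

For $x$ in the other $n$-clusters define $q_x$ by \eqref{qx}. Then $\|q_x\|_1\le1/(4\rho)$ and $\|Tq_x-e_x\|_1\le\delta_{n+1}^2$. For $x\notin R_n(\theta)$ use the vectors of \S\ref{Gn}, or $e_x/(v(\theta+x\cdot\omega)-E)$ if $n=0$. These also have norm at most $1/(4\rho)$. Lemmas \ref{param} and \ref{trace} give
\begin{equation}\label{count}
\cN(E+\rho)-\cN(E-\rho)\le\sum_{W\in\cW_n}\#P_W\,\big|\{\theta\in W:|D_W|\le8\rho\,b_W\#P_W\}\big| .
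\end{equation}
The measure on the right is at most $|W|$, and by Lemma \ref{divided}(b) it is at most $C_m(\rho\,b_W\#P_W/a_W)^{1/\mu_W}$. Take the geometric mean of these bounds with weights $1-\mu_W/m$ and $\mu_W/m$. Each term in \eqref{count} is then at most $C_m(\sigma_W\rho)^{1/m}$, and Lemma \ref{sigma} gives the H\"older bound.

Let $m=2$. For $d\cN$-a.e.\ $E$ we have $\beta_\omega(\cN(E))=0$ and $\|\cN(E)-k\cdot\omega\|\ne0$ for all $k$. Fix such an $E$. If step $n$ has at most one window, then Lemma \ref{label} and \eqref{gaplabel} give $\|\cN(E)-\lambda_n\cdot\omega\|\le\e^{\ell_n/K^4}$, which is impossible for large $n$. So from some step $n_0$ on there are two windows of order one, and no merging takes place. By (H3) and \eqref{close}, all these windows have $\#P_W\le2^{n_0}$ and $|D_W'|\ge\delta_{n_0}/2$. Now \eqref{count} gives $\cN(E+\rho)-\cN(E-\rho)=O(\rho)$ as $\rho\to0$. The singular part of a measure is carried by the points where its symmetric derivative is infinite. Hence $d\cN$ has no singular part.
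\end{proof}

\section{Necessity of the frequency condition}\label{secnec}
\begin{proof}[Proof of Theorem \ref{nec}]
Suppose the conclusion fails. Then $X_q(t)\le C(1+|t|)^p$ for some $0\le p<\frac q{60d}-1$. We show that $B(\omega)<\infty$. Constants may now depend on all the data.

Put $E_0=\max\Sigma$ and $Y(\theta)=E_0-H(\theta)\ge0$. The off-diagonal entries of $Y$ are non-positive. So for $\eta>0$ the entries of $(Y+\eta)^{-1}$ are non-negative, and they decrease when the diagonal of $Y$ is increased. They decay exponentially by the Combes--Thomas estimate.

\smallskip
\emph{Step 1: a positive solution.} Let $u_\eta=(Y(0)+\eta)^{-1}\mathbf 1$. By Schur's test, $\sup u_\eta\ge1/\eta$. Choose $x_\eta$ with $(1+\eta)u_\eta(x_\eta)\ge\sup u_\eta$. Along a sequence $\eta\to0$, the phases $x_\eta\cdot\omega$ converge to some $\theta_*$, and $u_\eta(x_\eta+\cdot)/u_\eta(x_\eta)$ converges pointwise to some $\psi$. We have
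$$Y(\theta_*)\psi=0,\qquad0\le\psi\le1=\psi(0).$$
The equation gives $\e\psi(y)\le\|E_0-v\|_\infty\psi(x)$ for neighbors $x,y$. So $f=\log\psi\le0$ is finite and Lipschitz.

\smallskip
\emph{Step 2: a concentrated trial function.} Let $\eta$ be small and $g=(Y(\theta_*)+\eta)^{-1}e_0$. Since $v$ is Lipschitz, $g\le(Y(\theta)+\frac\eta2)^{-1}e_0$ for $\|\theta-\theta_*\|\le c\eta$.

Take $F\in C^\infty(\R)$ equal to $1/(1+s)$ for $s\ge0$ and to $0$ for $s\le-\frac12$. Then $F$ and all its derivatives are in $L^2$, so $(1+|t|)^p\hat F(t)$ is integrable. Write $(Y+\frac\eta2)^{-1}=\frac2\eta F(\frac2\eta Y)$ as a Fourier integral and average over these $\theta$. This gives
$$\sum_x(1+|x|)^qg(x)\le C\eta^{-2-p}.$$
On the other hand, $1=\psi(0)=\eta\sum g(x)\psi(x)\le\eta\sum g(x)$. By the choice of $p$, the sites with $|x|>\eta^{-1/(60d)}$ contribute $o(1)$ to the last expression. Hence $g(x)\ge c\eta^{-1+1/60}$ for some $x$. The Cauchy--Schwarz inequality gives $g(x)^2\le g(0)/\eta$, so $g(0)\ge\eta^{-19/20}$.

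Put $\varphi=g/g(0)$. Then $\langle\varphi,(Y(\theta_*)+\eta)\varphi\rangle=1/g(0)$, and therefore
\begin{equation}\label{trial}
\|\varphi\|_2^2\le\eta^{-1/20},\qquad\langle\varphi,Y(\theta_*+z\cdot\omega)\varphi\rangle\le C\eta^{19/20}\quad\text{if }\|z\cdot\omega\|\le2\eta .
\end{equation}
Since $(Y(\theta_*)+\eta)\varphi\ge0$, the function $\log\varphi$ is Lipschitz uniformly in $\eta$, as in Step 1.

\smallskip
\emph{Step 3: the shape of $f$ near a resonant site.} Let $h(\eta)=\frac1{20}\log\frac1\eta$, and let $U$ be the component of $0$ in $\{\varphi\ge\eta^{1/20}\}$. We claim that for all $\eta\le\eta_0$, with $\eta_0$ small:
\begin{itemize}
\item[(a)] $\#U\le\eta^{-3/20}$;
\item[(b)] a path from $0$ on which $f\ge1-h(\eta)$ stays in $U$;
\item[(c)] $|f(z+x)-f(z)-f(x)|\le\eta^{1/4}$ if $\dist(x,U)\le1$ and $\|z\cdot\omega\|\le2\eta$.
\end{itemize}
Part (a) follows from \eqref{trial}. The function $\psi(z+\cdot)$ is a positive solution for $Y(\theta_*+z\cdot\omega)$. With $w=\log\varphi-f(z+\cdot)$, the ground state representation reads
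$$\langle\varphi,Y(\theta_*+z\cdot\omega)\varphi\rangle=\e\sum_{\text{edges }\{x,y\}}\varphi(x)\varphi(y)\,4\sinh^2\frac{w(x)-w(y)}2 .$$
By \eqref{trial}, $|w(x)-w(y)|\le C\eta^{17/40}$ on every edge with an endpoint in $U$. Summing along a path and using (a), we get
$$|f(z+x)-f(z)-\log\varphi(x)|\le C\eta^{11/40}\le\tfrac12\eta^{1/4}\qquad\text{if }\dist(x,U)\le1.$$
The case $z=0$ gives (b). Subtracting it from the general case gives (c).

\smallskip
\emph{Step 4: different sites carry different peaks.} Call $z\ne0$ \emph{active at level $s$} if $\|z\cdot\omega\|\le\eta_0$ and
$$f(z)-h(\|z\cdot\omega\|)+3<s<f(z).$$
Call $0$ active at every level $s<0$. We claim that two sites $z\ne z'$ active at level $s$ lie in different components of $\{f>s\}$.

Suppose not, and let $\|z'\cdot\omega\|\le\|z\cdot\omega\|=\eta$. Translating a path that joins them in $\{f>s\}$ by $-z$, we get a path $\pi$ from $0$ to $k=z'-z$. Induction along $\pi$, using (b) and (c), shows that $\pi\subset U$ and $f>2-h(\eta)$ on $\pi$. By (c),
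$$f(z')\le f(z)+f(k)+\eta^{1/4}\le f(z)+\eta^{1/4}.$$
The same argument with the roles exchanged gives $f(z)\le f(z')+\eta^{1/4}$; if $z'=0$, this is trivial. Hence $f(k)\ge-2\eta^{1/4}$.

As $\|k\cdot\omega\|\le2\eta$, part (c) now yields $f(k+x)\ge f(x)-3\eta^{1/4}$ on $U$. By induction and (b), the consecutive paths $\pi+jk$ lie in $U$ for $0\le j\le\frac13\eta^{-1/4}$. This contradicts (a) if $\eta_0$ is small.

\smallskip
\emph{Step 5: counting.} Let $S\ni0$ be finite and connected, and fix a spanning tree of $S$. Let $z\in S\setminus\{0\}$ be active at level $s$. By Step 4, the tree path from $z$ to $0$ leaves the component of $z$ in $\{f>s\}$. It does so through an edge $\{x,y\}$ with $f(y)\le s<f(x)$, and different $z$ give different edges. Integrating over $s$,
$$\sum_{z\in S,\ 0<\|z\cdot\omega\|\le\eta_0}\big(h(\|z\cdot\omega\|)-3\big)\le\sum_{\text{tree edges }\{x,y\}}|f(x)-f(y)|\le C\,\#S .$$
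Each remaining site contributes at most $\log(1/\eta_0)$ to the sum in \eqref{B}. Thus $B(\omega)<\infty$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{arith}}
(a) Let $S\ni0$ be connected, and let $S_j=\{x\in S:\|x\cdot\omega\|<\alpha_j/2\}$. The points of $S_j$ are more than $2^j$ apart. If $S_j\ne\{0\}$, the balls of radius $2^{j-1}$ around them are disjoint, and each contains at least $2^{j-1}$ points of $S$. So $\#(S_j\setminus\{0\})\le2^{1-j}\#S$, and
$$B(\omega)\le\log(2/\alpha_0)+\sum_{j\ge0}2^{1-j}\log(2/\alpha_{j+1}).$$
The bound $\|k\cdot\omega\|\ge e^{-2B(\omega)|k|}$ from \S\ref{pre} gives $\beta_\omega(0)\le2B(\omega)$.

(b) Suppose $\|k\omega\|\ge e^{-b|k|}$ for all $k\ne0$. Given $N\geq1$, take consecutive continued fraction denominators $Q\le N<Q^+$. Cut $\{1,\dots,N\}$ into at most $2N/Q$ blocks of at most $Q$ consecutive integers. In a block the points $k\omega$ are $1/(2Q)$-separated. The one closest to $0$ contributes at most $\log\|Q\omega\|^{-1}\le bQ$ to \eqref{B}. The others contribute at most $\sum_{i\le Q}\log(4Q/i)\le3Q$. Hence $B(\omega)\le2b+6$.

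(c) By the Borel--Cantelli lemma, for a.e.\ $(\omega_2,\dots,\omega_d)$ we have $\|x\cdot\omega\|\ge c|x|^{-d-1}$ for all $x$ off the first coordinate axis, and $\|y\omega_2\|\ge cy^{-2}$ for all integers $y\ne0$. By the first bound, $\omega$ is a Brjuno vector if $\omega_1$ is a Brjuno number, and $\beta_\omega(0)=0$ if $\beta_{\omega_1}(0)=0$. By the second, $\{y\omega_2:|y|\le C\eta^{-2}\}$ is $\eta$-dense in $\T$ for every $\eta\in(0,1)$.

Let $\omega_1$ not be a Brjuno number. Then $\sum Q^{-1}\log Q^+$ diverges, where $Q<Q^+$ runs over its consecutive denominators. The terms with $Q^+<Q^{10}$ have a finite sum. Let $Q_1<Q_2<\cdots$ be the other denominators, starting from a large one, and put $\eta_i=(Q_i^+)^{-1/4}$. Let $\mathbf e=(1,0,\dots,0)$.

We claim that for all $a\in\Z^d$ and $N\ge Q_i^+$ there is a walk from $a$ to $a+N\mathbf e$ of length at most $L_iN$ with the following property. For each $1\le j\le i$ it contains at least $\pi_iN/Q_j$ sites with $\|x\cdot\omega\|\le2\eta_j$ whose first coordinates are distinct and lie in $[a_1,a_1+N)$. Here
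$$L_0=\pi_0=1,\qquad L_i=L_{i-1}+C\eta_i,\qquad\pi_i=\big(1-(Q_i^+)^{-3/20}\big)\pi_{i-1}.$$
For $i=0$ and any $N\geq1$ take the segment. For $i\ge1$ put $p=\lfloor(Q_i^+)^{3/4}\rfloor$. Cut the segment into blocks of length $pQ_i\le(Q_i^+)^{17/20}$ and a shorter remainder, which we traverse directly. At the start of a block move at most $C\eta_i^{-2}$ steps along the second axis, to a site $x$ with $\|x\cdot\omega\|\le\eta_i$. The sites $x+sQ_i\mathbf e$, $0\le s\le p$, have phases within $\eta_i+p/Q_i^+\le2\eta_i$ of $0$. Join consecutive ones by the walks of stage $i-1$, which is possible as $Q_i\ge Q_{i-1}^+$ for $i\geq2$. Then return to the segment. This proves the claim.

We have $\sup L_i<\infty$ and $\inf\pi_i>0$. Let $S$ consist of $0$ and the walk of stage $i$ with $a=\mathbf e$. The numbers $h_j=\log\frac1{2\eta_j}$ satisfy $h_{j+1}\ge2h_j$. So for each $x\neq0$, the sum of the $h_j$ with $\|x\cdot\omega\|\le2\eta_j$ is at most $2\log\|x\cdot\omega\|^{-1}$. Therefore $B(\omega)\ge c\sum_{j\le i}h_j/Q_j$ for all $i$, and $B(\omega)=\infty$. For the last assertion, choose $\omega_1$ whose $j$-th pair of denominators has $Q^{-1}\log Q^+\asymp1/j$. \qed

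\end{document}
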